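\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The Mass of Typical Hecke--Maass Forms on Small Balls]{On the Mass of Typical Hecke--Maass Forms on Balls near the Planck Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $b<3/2$, almost all Hecke--Maass cusp forms on the modular surface fail to equidistribute on balls of radius $(\log t)^b/t$, where $t$ is the spectral parameter. The random wave model predicts equidistribution for every $b>1$, so this prediction is false for a set of forms of density one.
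\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a real-valued Hecke--Maass cusp form for $\mathrm{SL}_2(\mathbb{Z})$ with Laplace eigenvalue $\tfrac14+t_f^2$, normalized to have norm one with respect to $d\mu=y^{-2}dx\,dy$. By Weyl's law, there are $\sim T^2/12$ such forms with $0<t_f\le T$. If $B\subset\Hb$ is the ball with centre $z$ and radius $R/t_f$, put
$$ M_f(z,R):=\frac{\pi/3}{\mu(B)}\int_B f^2\,d\mu .$$
The mean of this quantity over the modular surface is $1$, and $R$ measures the radius in units of the Planck scale $1/t_f$. Let $\beta$ be the infimum of those $b>0$ for which
$$ M_f\big(z,(\log t_f)^b\big)\to 1 \quad\text{locally uniformly in } z$$
along some set of forms of density one, with $\beta=\infty$ if there is no such $b$. Typical eigenfunctions of a chaotic system are expected to resemble random waves \cite{Be,HR}, and this model predicts that $\beta\le1$. We show, unconditionally, that the prediction is wrong.

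\begin{theorem}\label{th}
Let $0<b<3/2$ and $\varepsilon>0$, and let $U\subset\Hb$ be a non-empty bounded open set. Then all but $o(T^2)$ of the forms with $t_f\le T$ satisfy
$$ \sup_{z\in U} M_f\big(z,(\log t_f)^b\big)\ \ge\ (\log t_f)^{1-2b/3-\varepsilon}.$$
In particular, $\beta\ge3/2$.
\end{theorem}

Here is what was known before. On balls of fixed size, equidistribution is a theorem of Lindenstrauss \cite{Li} and Soundararajan \cite{S2}. Luo \& Sarnak \cite{LS} obtained it for almost all forms on balls of radius $t_f^{-\delta}$, for a small $\delta>0$. Assuming the generalized Lindel\"of Hypothesis, Young \cite{Y} reached every $\delta<1/3$ for all forms, and Humphries \cite{Hu} reached every $\delta<1$ for almost all centres. In the other direction, Humphries used the large values found by Mili\'cevi\'c \cite{Mi} to show that $M_f(z,(\log t_f)^b)$ is unbounded at each fixed Heegner point $z$, for every $b$. By the local Weyl law, a sequence of forms along which the mass tends to infinity at a fixed centre has density zero, so that result gives no information about $\beta$. On the flat torus, where the geodesic flow is integrable, a failure at logarithmic scales was found by Granville \& Wigman \cite{GW}.

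The interest of $\beta$ is that it tests the random wave model after all sparse families of exceptions have been discarded; see Han \cite[\S1.2]{Han} for a discussion of what the model predicts for typical eigenfunctions. The threshold for random waves is due to de Courcy-Ireland \cite{C1}: with high probability, a random spherical harmonic of degree $t$ equidistributes on all balls of radius $R/t$ as soon as $R/\log t\to\infty$.\footnote{For random waves on an arbitrary compact surface, this is proved in \cite{C2} under the stronger condition $R/(\log t)^2\to\infty$.} Theorem \ref{th} shows that Hecke--Maass forms miss this threshold by a power of $\log t$, and that the forms which do so are the typical ones.

\section{A method for detecting concentration of mass near Heegner points}

Let $f_k$ be the Maass form of weight $2k$ and norm one obtained from $f$ by raising operators. The following lemma reduces our problem to finding large values of $f_k$.

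\begin{lemma}\label{ball}
If $t_f$ is large and $2\le 2k\le R\le(\log t_f)^2$, then $M_f(z,R)\gg |f_k(z)|^2/R$.
\end{lemma}

\begin{proof}
Write $t=t_f$. In geodesic polar coordinates about $z$, the $k$-th Fourier coefficient of $f$ on the circle of radius $r$ has modulus $|f_k(z)\Phi_k(r)|$, where
$$\Phi_k(r)=\frac1{2\pi}\int_0^{2\pi}(\cosh r-\sinh r\cos\alpha)^{-1/2-it}e^{ik\alpha}\,d\alpha$$
is the matrix coefficient of the principal series between unit vectors of weights $0$ and $2k$. For $r\le R/t$ we have $\Phi_k(r)=i^kJ_k(tr)+O(R^2/t)$. By Bessel's inequality, it suffices to show that
$$\int_0^R J_k(x)^2x\,dx=\tfrac12\big(R^2J_k'(R)^2+(R^2-k^2)J_k(R)^2\big)\gg R.$$
The function $y=\sqrt{x}J_k(x)$ satisfies $y''+\rho y=0$ with $\rho=1-(k^2-\frac14)/x^2$. As $\rho$ increases, $y^2+y'^2/\rho$ decreases for $x>k$, and its limit is $2/\pi$. Since $\rho(R)\ge3/4$, it follows that $J_k(R)^2+J_k'(R)^2\gg 1/R$.
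\end{proof}

From now on, fix $0<b<3/2$ and $0<\varepsilon<1/10$, let $T$ be large, and put
$$\nu=\log\log T,\qquad Q=(\log T)^{3-2b/3+\varepsilon}.$$
Let $q\equiv3\pmod 4$ run over the primes in $(Q,2Q]$, and write $\chi=(\frac{-q}{\cdot})$. By Page's theorem, for a suitable constant $c_0>0$, at most one of the functions $L(s,\chi)$ has a real zero exceeding $1-c_0/\nu$. We discard this $q$ if it exists. Let $\G$ be the set of pairs $g=(q,\xi)$, where $\xi$ is a character of the group of fractional ideals of $\mathbb{Q}(\sqrt{-q})$ such that
$$\xi\big((\alpha)\big)=(\alpha/|\alpha|)^{2k}\quad\text{for some integer } 1\le k\le\tfrac12(\log T)^b.$$
Write $g'\sim g$ if $g'$ and $g$ have the same $q$ and $k$. Each equivalence class has $h(-q)=q^{1/2+o(1)}$ elements, so
\begin{equation}\label{size}
|\G|=(\log T)^{9/2+3\varepsilon/2+o(1)}.
\end{equation}
All of our estimates are uniform over $\G$. The data attached to $g'$ are written $q',\xi',\chi'$.

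The numbers $a_g(n)=\sum_{N\mathfrak a=n}\xi(\mathfrak a)$ are real and bounded by the divisor function. They are the normalized coefficients of a cuspidal newform, also denoted by $g$, of weight $2k+1$, level $q$ and character $\chi$. If $\lambda(n)=\lambda_f(n)$ are the Hecke eigenvalues of $f$, set
$$L(s,f\times g)=L(2s,\chi)\sum_{n\ge1}\frac{\lambda(n)a_g(n)}{n^s},\qquad L_g=L_g(f)=L(\tfrac12,f\times g).$$

We use Waldspurger's formula in the explicit form of Martin \& Whitehouse \cite[Theorem 4.1]{MW}; see \cite[\S4]{N} for the translation to Heegner points $z_{\mathfrak a}$. Given $q$ and $k$, there is a function $F$ on the class group with $|F(\mathfrak a)|=|f_k(z_{\mathfrak a})|$ whose Fourier coefficients, taken with respect to the uniform probability measure, are indexed by the corresponding $g$ and satisfy
\begin{equation}\label{wald}
|\widehat F(g)|^2=C_0\,\frac{\sqrt q}{h(-q)^2}\,\frac{L_g(f)}{L(1,\sym^2f)} .
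\end{equation}
Here $C_0>0$ is absolute, because the archimedean factor in \cite{MW} cancels the gamma factors of the completed $L$-functions up to a constant. In particular, $L_g\ge0$. We also use the bound of Luo \cite{Lu},
\begin{equation}\label{luo}
\sum_{t_f\le 2T}L(1,\sym^2f)\ll T^2 .
\end{equation}
Our main task is to prove the following statement about central values.

\begin{proposition}\label{large}
For all but $o(T^2)$ of the forms with $T\le t_f\le2T$, there is some $g\in\G$ such that
\begin{equation}\label{goal}
L_g>(\log T)^{5/2-\varepsilon}+(\log T)^{1/2}\sum_{g'\sim g,\ g'\ne g}L_{g'} .
\end{equation}
\end{proposition}

Theorem \ref{th} follows quickly from this. If \eqref{goal} holds, then by \eqref{wald} and Parseval's identity, $|F(\mathfrak a)|\ge\frac12|\widehat F(g)|$ for all but $o(h(-q))$ classes $\mathfrak a$. By Duke's theorem \cite{D}, a positive proportion of the Heegner points of discriminant $-q$ have a representative in $U$. By \eqref{luo}, we may suppose that $L(1,\sym^2f)\le\nu$. Hence Lemma \ref{ball} gives a point $z\in U$ with
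$$M_f\big(z,(\log t_f)^b\big)\ \ge\ \frac{(\log T)^{5/2-\varepsilon+o(1)}}{Q^{1/2}(\log T)^b}=(\log T)^{1-2b/3-3\varepsilon/2+o(1)}.$$
We obtain the theorem on renaming $\varepsilon$ and summing over dyadic intervals.

A heuristic explains the choice of $Q$. Following Keating \& Snaith \cite{KS}, one expects $\log L_g$ to be roughly normal with mean $-\nu/2$ and variance $\nu$. If $Q=(\log T)^a$, then $\G$ has about $(\log T)^{3a/2+b}$ members, and the largest $L_g$ should be about $(\log T)^{\sqrt{3a+2b}-1/2}$. The resulting mass is $\log T$ raised to the power
\begin{equation}\label{heur}
\sqrt{3a+2b}-\tfrac12-\tfrac a2-b ,
\end{equation}
which is largest when $3a+2b=9$. The gain over random waves comes from letting $k$ vary, since a ball of radius $R/t_f$ detects about $R$ angular frequencies.

To prove Proposition \ref{large}, we sum both sides of \eqref{goal} against non-negative weights $W_g$ and compare the results. This comparison of weighted means is the principle behind the method of Montgomery \& Odlyzko \cite{MO} and the resonance method of Soundararajan \cite{S1}. Since we want a conclusion for almost all $f$, the weighted sum must also have small variance. We therefore choose $W_g$ to confine a sum over primes to a short window, as in the truncated second moment method used in \cite{ABBRS}. Measures weighted by central values were studied in a related way in \cite{BELP}.

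\section{Mean Values: twisted moments of $L_g$}

Fix a smooth function $\phi\ge0$ supported in $[\frac12,3]$ and equal to $1$ on $[\frac23,\frac52]$. Let $h_0(t)=\int_{\mathbb R}\phi(|\tau|/T)e^{-(t-\tau)^2}d\tau$, and define
$$\langle \Psi\rangle=\frac1{\mathcal N}\sum_f\frac{2h_0(t_f)\Psi(f)}{L(1,\sym^2f)},\qquad \mathcal N=\frac1{\pi^2}\int_{\mathbb R}h_0(t)\,t\tanh(\pi t)\,dt\asymp T^2 .$$
We compare these averages with a random model. Let $X(p)$ be independent Sato--Tate variables, extended to all integers by the Hecke relations, so that $\E X(m)X(n)=1_{m=n}$. Put $w_0=\exp(\nu^3)$, $w_1=T^{1/\nu^{10}}$, and
$$E_g=\prod_{p\le w_1}E_{g,p},\qquad E_{g,p}=\Big(1-\frac{\chi(p)}p\Big)^{-1}\sum_{j\ge0}\frac{a_g(p^j)X(p^j)}{p^{j/2}}>0 .$$

\begin{proposition}\label{moments}
There are absolute constants $\delta,C_1>0$ with the following property. If $\ell\le T^\delta$ has no prime factor exceeding $w_1$, and $g\neq g'$, then
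\begin{align}
\langle\lambda(\ell)\rangle&=\E X(\ell)+O(T^{-\delta}),\label{m0}\\
\langle\lambda(\ell)L_g\rangle&=2\kappa_g\,\E[X(\ell)E_g]+O(T^{-\delta}),\label{m1}\\
\langle\lambda(\ell)L_gL_{g'}\rangle&=4\kappa_{g,g'}\,\E[X(\ell)E_gE_{g'}]+O(T^{-\delta}),\label{m2}\\
|\langle\lambda(\ell)L_g^2\rangle|&\le(\log T)^{1+o(1)}\,\vartheta_g(\ell)\ell^{-1/2}+O(T^{-\delta}).\label{m3}
\end{align}
Here $\kappa_g$ and $\kappa_{g,g'}$ are $1+o(1)$ and independent of $\ell$. The function $\vartheta_g$ is multiplicative, with $\vartheta_g(p)=2|a_g(p)|+C_1/p$ and $\vartheta_g(p^j)=C_1(j+1)^3$ for $j\ge2$.
\end{proposition}

Related second moments are evaluated in \cite{KMV,BH,HL}, and our proof follows the pattern of \cite{KMV,BH}. In this section $Z=T^\eta$, where $\eta>0$ is a small absolute constant, and $\ell\le Z$. The exponents in $Z^{O(1)}$ may have either sign and are bounded independently of $\eta$. \emph{Negligible} means $O_A(T^{-A})$ for every $A$. A function of positive variables is \emph{flat} if any $j$ applications of the operators $y\,\partial/\partial y$ give a function that is $\ll_j Z^{O(j+1)}$.

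\subsection*{Sums over primes}
Let $\alpha_1(p),\alpha_2(p)$ be the roots of $x^2-a_g(p)x+\chi(p)$. For any $g,g'\in\G$, put
$$\mathcal L(s)=\prod_p\prod_{i,j}\big(1-\alpha_i(p)\alpha'_j(p)p^{-s}\big)^{-1}.$$
Apart from Euler factors at $q$ and $q'$, this equals $L(s,\xi\xi')L(s,\xi\overline{\xi'})$ if $q=q'$. Otherwise it is the $L$-function of the character $(\xi\circ N)(\xi'\circ N)$ of the biquadratic field. As $h(-q)$ is odd and $k,k'\ge1$, each of these characters has either non-zero angular frequency or odd order greater than $1$. The only exception is $\xi\overline{\xi'}=1$ when $g=g'$, which contributes $\zeta(s)L(s,\chi)$. Thus $\mathcal L$ is entire for $g\ne g'$, and there are no exceptional zeros. All conductors are $e^{O(\nu)}$, so the prime number theorem for these $L$-functions \cite[Chapter 5]{IK} gives
\begin{equation}\label{pnt}
\sum_{y<p\le y'}\frac{\chi(p)}p\ll e^{-\nu},\qquad \sum_{y<p\le y'}\frac{a_g(p)a_{g'}(p)-1_{g=g'}}p\ll e^{-\nu}\qquad(w_0\le y<y').
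\end{equation}

\subsection*{Shifted convolutions}
For $(a,c)=1$ and $\Psi\in C_c^\infty(0,\infty)$, Voronoi's formula \cite[Appendix A]{KMV} states that
\begin{equation}\label{vor}
\begin{split}
&\sum_m a_g(m)e\Big(\frac{am}c\Big)\Psi(m)\\
&\qquad=\frac{2\pi\omega}{c\sqrt{q_c}}\sum_m a_g(m)e\Big(-\frac{\overline{aq_c}\,m}c\Big)\int_0^\infty\Psi(y)J_{2k}\Big(\frac{4\pi}c\sqrt{\frac{my}{q_c}}\Big)dy .
\end{split}
\end{equation}
If $q\mid c$, then $q_c=1$ and $\omega=i^{2k+1}\chi(a)$. If $q\nmid c$, then $q_c=q$ and $\omega=\omega_g\chi(c)$ with $|\omega_g|=1$. Since $k^2=o(Z)$, for $x\ge Z$ the function $\sqrt xJ_{2k}(x)$ is a combination of $e^{ix}$ and $e^{-ix}$ with flat coefficients.

\begin{lemma}\label{shift}
Let $L,r$ be integers with $1\le L,|r|\le Z^{O(1)}$, and let $\Psi$ be flat and supported in $[Y,2Y]$, where $Y=T^2Z^{O(1)}$. Then, for all $g,g'\in\G$,
$$\sum_n a_g(Ln+r)a_{g'}(n)\Psi(n)\ll T^{9/5}Z^{O(1)}.$$
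\end{lemma}

\begin{proof}
This is a case of a theorem of Harcos \cite[Theorem 1 and the addendum to \S1]{Har}. We recall his argument to show the uniformity in $g$ and $g'$. The sum equals $\int_0^1S(\alpha)S'(-L\alpha)e(-r\alpha)\,d\alpha$, where $S$ and $S'$ are exponential sums of length $T^2Z^{O(1)}$ with coefficients $a_g$ and $a_{g'}$ and flat weights.

Write $\alpha=a/c+\theta$ with $c\le T$ and $|\theta|\le1/(cT)$, and apply \eqref{vor}. Only $m\le Z^{O(1)}$ matter. Each integral is $\ll cTZ^{O(1)}$, trivially if the argument of $J_{2k}$ is $O(Z)$ and by the second derivative test otherwise. Hence $S,S'\ll TZ^{O(1)}$.

Now use Jutila's circle method \cite[Proposition 2]{Har}, with intervals of radius $T^{-2}$ and the moduli $c\in[C,2C]$ divisible by $Lqq'$, where $C=T^{6/5}$. The error is $\ll T^3C^{-1}Z^{O(1)}$. On each interval, apply \eqref{vor} to $S$ and $S'$ with moduli $c$ and $c/L$. Each dual sum has $C^2T^{-2}Z^{O(1)}$ non-negligible terms, each $\ll T^2C^{-1}Z^{O(1)}$. The sum over $a$ is a Kloosterman sum with character $\chi\chi'$, and is $\ll C^{1/2}Z^{O(1)}$ because $r\ne0$. So the intervals contribute $\ll C^{3/2}Z^{O(1)}$. Both bounds equal $T^{9/5}Z^{O(1)}$.
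\end{proof}

\subsection*{The trace formula}
The root number of $L(s,f\times g)$ is $+1$ for $f$ of either parity. Hence $L_g=2\sum_m a_g(m)\lambda(m)m^{-1/2}V_g(m,t_f)$, where
\begin{equation}\label{afe}
\begin{split}
V_g(y,t)&=\frac1{2\pi i}\int_{(1)}y^{-u}\gamma_g(u,t)L(1+2u,\chi)e^{u^2}\frac{du}u,\\
\gamma_g(u,t)&=\Big(\frac q{4\pi^2}\Big)^u\prod_\pm\frac{\Gamma(\frac12+k+u\pm it)}{\Gamma(\frac12+k\pm it)} .
\end{split}
\end{equation}
By Stirling's formula, $y^it^j\partial_y^i\partial_t^jV_g\ll Z(1+y/ZT^2)^{-A}$ for $|t|\asymp T$.

To evaluate $\langle\lambda(\ell)L_gL_{g'}\rangle$, where $g=g'$ is allowed, we combine $\lambda(\ell)$ with the series for $L_{g'}$ by the Hecke relations and apply Kuznetsov's formula \cite[Chapter 16]{IK}. The Eisenstein series contribute
$$\ll \frac{Z}{T^2}\int_{|t|\le4T}\big|L(\tfrac12+it,g)L(\tfrac12+it,g')\big|^2dt\ll T^{-\delta_0}Z^{O(1)}$$
for an absolute $\delta_0>0$. Here we bound one factor by the subconvexity theorem of Michel \& Venkatesh \cite{MV}, and the other in mean square by the mean value theorem for Dirichlet polynomials.

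Write $N=n\ell/d$, and define
$$D_\ell(u,v)=\sum_{d\mid\ell}\sum_{n\ge1}\frac{a_g(N)a_{g'}(dn)}{N^{1/2+u}(dn)^{1/2+v}}\qquad(\re(u+v)>0),$$
$$\Omega(u,v)=\frac{L(1+2u,\chi)L(1+2v,\chi')}{\pi^2\mathcal N}\int_{\mathbb R}h_0(t)\gamma_g(u,t)\gamma_{g'}(v,t)\,t\tanh(\pi t)\,dt,$$
$$I^\pm=\frac4{(2\pi i)^2}\int_{(2)}\int_{(1)}\Omega(\pm u,v)D_\ell(\pm u,v)e^{u^2+v^2}\frac{du\,dv}{uv}.$$
The diagonal term of the trace formula is $I^+$. The Kloosterman term is
\begin{equation}\label{kl}
\frac4{\mathcal N}\sum_{d\mid\ell}\sum_{m,n,c\ge1}\frac{a_g(m)a_{g'}(dn)}{\sqrt{mdn}}\,\frac{S(m,N;c)}c\,H\Big(\frac{4\pi\sqrt{mN}}c;m,dn\Big),
\end{equation}
where, with $h(t)=h_0(t)V_g(y,t)V_{g'}(y',t)$ and $\tilde h(\zeta)=\int_{\mathbb R} h(t)t\tanh(\pi t)e^{2it\zeta}dt$,
\begin{equation}\label{H}
H(x;y,y')=\frac{2i}\pi\int_{\mathbb R}J_{2it}(x)\frac{h(t)\,t}{\cosh\pi t}\,dt=\frac2{\pi^2}\int_{\mathbb R}\cos(x\cosh\zeta)\tilde h(\zeta)\,d\zeta .
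\end{equation}

\begin{lemma}\label{off}
The sum \eqref{kl} equals $\omega' I^-+O(T^{-1/5}Z^{O(1)})$, where $|\omega'|=1$.
\end{lemma}

\begin{proof}
Put $\Delta=(1+y/ZT^2)(1+y'/ZT^2)$. Integration by parts gives
$$\tilde h(\zeta)\ll Z^2T^2(1+T|\zeta|)^{-A}\Delta^{-A}.$$
Thus $H\ll Z^2T\Delta^{-A}$, and we may restrict the last integral in \eqref{H} to $|\zeta|\le Z^{1/4}/T$ with a negligible error. For $x\le T^2Z^{O(1)}$, the restricted integral is $T$ times a combination of $e^{ix}$ and $e^{-ix}$ whose coefficients are flat in $x,y,y'$.

Suppose that $x\le T^2/Z$. Then $\cos(x\cosh\zeta)$ is bounded on the complex disc $|\zeta|\le Z^{1/2}/T$, so on the restricted range it agrees with a Taylor polynomial of bounded degree up to a negligible error. The moments of $\tilde h$ are negligible, because the derivatives of $h$ at $0$ are. Hence $H\ll(T\Delta)^{-A}$. For $x\le1$, moving the first integral in \eqref{H} to $\im t=-2/5$ also gives $H\ll x^{4/5}T^{O(1)}$. Together, these bounds show that
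\begin{equation}\label{smallx}
H(x;y,y')\ll x^{3/4}(T\Delta)^{-A}\qquad(x\le T^2/Z).
\end{equation}
By Weil's bound, we may therefore restrict \eqref{kl} to $c\le Z^{O(1)}$ and, by smooth dyadic partitions of unity, to $m$ and $n$ of size $T^2Z^{O(1)}$.

Open the Kloosterman sum and apply \eqref{vor} to the sum over $m$. The phases in the resulting integrals are $4\pi\sqrt y\,(\pm\sqrt N\pm\sqrt{m/q_c})/c$. By repeated integration by parts, only opposite signs matter, and only the terms $m=q_cN+r$ with $|r|\le Z^{O(1)}$.

Fix $c$, $d$ and $r\neq0$. The surviving phase is flat in $y$ and $n$, so the $y$-integral divided by $\sqrt{dn}$ is a flat function of $n$. We insert the relation
$$a_{g'}(dn)=\sum_{e\mid(d,n)}\mu(e)\chi'(e)a_{g'}(d/e)a_{g'}(n/e)$$
and apply Lemma \ref{shift}. As $\mathcal N\asymp T^2$, the terms with $r\ne0$ contribute $O(T^{-1/5}Z^{O(1)})$.

Now let $r=0$. The sum over $a$ modulo $c$ vanishes if $q\mid c$, and equals $\omega_g\chi(c)\varphi(c)$ otherwise. Also $a_g(qN)=a_g(q)a_g(N)$ with $|a_g(q)|=1$. The bounds above for $H$ let us remove all truncations with a negligible error. Up to a constant of modulus one, we are left with
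\begin{equation}\label{zero}
\frac{8\pi}{\mathcal N\sqrt q}\sum_{d\mid\ell}\sum_n\frac{a_g(N)a_{g'}(dn)}{\sqrt{dn}}\sum_c\frac{\chi(c)\varphi(c)}{c^2}\int_0^\infty J_{2k}(x)H(x;y,dn)\frac{dy}{\sqrt y},
\end{equation}
where $x=4\pi\sqrt{yN}/c$. Insert the first formula in \eqref{H}, and then \eqref{afe} on the lines $\re u=1$ and $\re v=2$. Everything converges absolutely, since $k\ge1$. We have
$$y^{-1/2-u}dy=2\Big(\frac c{4\pi}\Big)^{1-2u}N^{u-1/2}x^{-2u}dx,\qquad \sum_c\frac{\chi(c)\varphi(c)}{c^{1+2u}}=\frac{L(2u,\chi)}{L(1+2u,\chi)},$$
and the sum over $d$ and $n$ becomes $D_\ell(-u,v)$. The Weber--Schafheitlin integral \cite[\S13.41]{W} and the reflection formula give
$$\int_0^\infty J_{2k}(x)J_{2it}(x)\frac{dx}{x^{2u}}=\frac{(-1)^k\Gamma(2u)\cos\pi(u+it)}{4^u\pi}\Big(\frac q{4\pi^2}\Big)^{2u}\frac{\gamma_g(-u,t)}{\gamma_g(u,t)} .$$
Only the odd part $-i\sin(\pi u)\sinh(\pi t)$ of the cosine survives the integration over $t$. Finally, since $\chi$ is odd,
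$$2q^{2u-1/2}(2\pi)^{-2u}\Gamma(2u)\sin(\pi u)L(2u,\chi)=L(1-2u,\chi).$$
Collecting these factors, we find that \eqref{zero} equals $(-1)^kI^-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
Put $s=1+u+v$, and let $\mathcal L_p$ be the Euler factor of $\mathcal L$ at $p$. By multiplicativity,
$$D_\ell(u,v)=\frac{\mathcal L(s)}{\sqrt\ell}\prod_{p\nmid\ell}\Big(1-\frac{\chi\chi'(p)}{p^{2s}}\Big)\prod_{p^j\|\ell}\frac1{\mathcal L_p(s)}\sum_{i=0}^j\sum_{n\ge0}\frac{a_g(p^{n+j-i})a_{g'}(p^{n+i})}{p^{ns+(j-i)u+iv}} .$$
This continues $D_\ell$ to $\re s>1/2$.

Suppose that $g\ne g'$, so that $\mathcal L$ is entire. In $I^-$, move first $u$ to $\re u=1/5$ and then $v$ to $\re v=1/10$. No pole is crossed, and Stirling's formula and convexity give $I^-\ll T^{-1/5}Z^{O(1)}$. In $I^+$, move both lines to real part $-1/10$. This gives
$$I^+=4L(1,\chi)L(1,\chi')D_\ell(0,0)+O(T^{-1/5}Z^{O(1)}).$$
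In the Euler product of the main term, the primes $p\le w_1$ contribute exactly $\E[X(\ell)E_gE_{g'}]$. The remaining primes contribute a factor independent of $\ell$, which is $1+o(1)$ by \eqref{pnt}. Taking $\eta$ and then $\delta$ small enough proves \eqref{m2}.

Suppose that $g=g'$. In both $I^+$ and $I^-$, move the lines to $\re u=1/\log T$ and $\re v=2/\log T$. There the two products in the formula for $D_\ell(\pm u,v)$ are together $O(\vartheta_g(\ell))$, if $C_1$ is large enough. By convexity, each $L$-function other than $\zeta(1\pm u+v)$ is at most $(\log T)^{o(1)}(1+|u|+|v|)$. Therefore
$$I^\pm\ll(\log T)^{o(1)}\frac{\vartheta_g(\ell)}{\sqrt\ell}\iint\frac{|du\,dv|}{|u|\,|v|\,|v\pm u|}\ll(\log T)^{1+o(1)}\frac{\vartheta_g(\ell)}{\sqrt\ell},$$
which proves \eqref{m3}.

For \eqref{m0} and \eqref{m1}, the relevant Bessel arguments are at most $TZ^{O(1)}$, so the Kloosterman term is negligible by the proof of \eqref{smallx}. The Eisenstein term is $O(T^{-1}Z^{O(1)})$. The diagonal terms are, respectively, $1_{\ell=1}$ and $2L(1,\chi)a_g(\ell)\ell^{-1/2}+O(T^{-1/5}Z^{O(1)})$, and we conclude by \eqref{pnt}.
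\end{proof}

\section{Large Values: a lower bound for $\beta$}

We now prove Proposition \ref{large}. Put
$$\sigma=\sum_{w_0<p\le w_1}\frac1p=\nu+O(\log\nu),\qquad K=2\lfloor3\sigma/2\rfloor .$$
With the convention $\lambda(p^{-1})=0$, define the real quantities
$$S_g=\sum_{\substack{p\le w_0,\ j\ge1\\ p^j\le w_1}}\frac{\big(\alpha_1(p)^j+\alpha_2(p)^j\big)\big(\lambda(p^j)-\lambda(p^{j-2})\big)}{jp^{j/2}},\qquad P_g=\sum_{w_0<p\le w_1}\frac{a_g(p)\lambda(p)}{\sqrt p}.$$
Our weight is
$$W_g=\exp\Big(-S_g-\frac{S_g^2}{\sqrt\nu}-(P_g-K)^2\Big).$$
The factor $e^{-S_g}$ removes the small primes, through which different $L_g$ are correlated. The last term confines $P_g$ to a window about $K$. Inside $\E$, these symbols denote the same expressions with $X$ in place of $\lambda$.

\begin{lemma}\label{transfer}
Let $(\Lambda,\mathcal E)$ be one of the pairs $(1,1)$, $(L_{g_1},2\kappa_{g_1}E_{g_1})$ or $(L_{g_1}L_{g_2},4\kappa_{g_1,g_2}E_{g_1}E_{g_2})$, where $g_1\ne g_2$. Let $W$ be $W_g$ or $W_gW_{g'}$. Then
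$$\langle\Lambda W\rangle=\E[\mathcal EW]+O(e^{-\nu^2/5}).$$
\end{lemma}

\begin{proof}
By Fourier inversion, $W=\int\psi(\tau)e^{iY}d\tau$. Here $\tau$ lies in $\mathbb R^2$ or $\mathbb R^4$, $Y$ is the linear combination of the sums $S$ and $P$ with coefficients $\tau$, and $\psi(\tau)\ll e^{\nu-|\tau|^2/4}$. Both $\Lambda$ and $\mathcal E$ are non-negative, and $\E\mathcal E^2$ and $\langle\Lambda\rangle$ are at most $e^{O(\nu)}$. We may therefore discard $|\tau|>\nu$.

For $|\tau|\le\nu$, take $J=\lceil\nu^4\rceil$ and use
$$\Big|e^{iY}-\sum_{j<2J}\frac{(iY)^j}{j!}\Big|\le\frac{Y^{2J}}{(2J)!}.$$
For $j\le2J$, the power $Y^j$ is a linear combination of $\lambda(\ell)$, where $\ell\le w_1^{2J}=T^{o(1)}$ has no prime factor exceeding $w_1$. The absolute values of its coefficients sum to at most $w_1^{O(J)}=T^{o(1)}$. Hence $\langle\Lambda Y^j\rangle=\E[\mathcal EY^j]+O(T^{-\delta/2})$ by Proposition \ref{moments}.

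It remains to bound the remainder in the model. There $Y$ is a sum over $p\le w_1$ of independent variables of size $O(\nu/\sqrt p)$ and mean $O(\nu/p)$. Hoeffding's inequality gives $(\E Y^{4J})^{1/(4J)}\ll\nu(\nu+\sqrt{J\nu})\ll\nu^{7/2}$. By Cauchy's inequality, $\E[\mathcal EY^{2J}]/(2J)!\ll e^{-J}$, and the lemma follows.
\end{proof}

For $j\in\{0,1\}$, put
$$m_j=\frac1{\sqrt{1+2\sigma}}\exp\Big(-\frac{(K-j\sigma)^2}{1+2\sigma}\Big)\asymp\frac{e^{-(3-j)^2\sigma/2}}{\sqrt\sigma},$$
so that $m_0=(\log T)^{-9/2+o(1)}$ and $m_1=(\log T)^{-2+o(1)}$.

\begin{lemma}\label{means}
For $g\neq g'$ we have
\begin{gather}
\langle W_g\rangle+\langle L_{g'}W_g\rangle\le(\log T)^{-9/2+o(1)},\label{e0}\\
\langle L_gW_g\rangle=(2+o(1))m_1,\qquad\langle L_gL_{g'}W_gW_{g'}\rangle=(4+o(1))m_1^2,\label{e1}\\
\langle L_g^2W_g^2\rangle\le(\log T)^{1/2+o(1)}.\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
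By Lemma \ref{transfer}, we may prove \eqref{e0} and \eqref{e1} in the model. There we have, uniformly,
$$E_g=e^{S_g+o(1)}E^\sharp_g,\qquad E_g^\sharp=\prod_{w_0<p\le w_1}E_{g,p},$$
and the primes up to $w_0$ are independent of the others. Since $\sum_{p\le w_0}1/p\ll\log\nu$, we have $\E S_g^2\ll(\log\nu)^2$. It follows that
\begin{equation}\label{sp}
\E e^{-S_g^2/\sqrt\nu}=1+o(1),\qquad \E e^{-(S_g^2+S_{g'}^2)/\sqrt\nu}=1+o(1).
\end{equation}
Multiplying the expectations at the individual primes also gives
\begin{equation}\label{sp2}
\E e^{-S_g}+\E e^{S_{g'}-S_g}\ll\nu^{O(1)}.
\end{equation}

For the larger primes, let $j,j'\in\{0,1\}$, let $|s|,|s'|\le\nu$, and consider
$$\mathcal M(s,s')=\E\big[(E_g^\sharp)^j(E_{g'}^\sharp)^{j'}e^{sP_g+s'P_{g'}}\big].$$
Its factor at $p$ is $1+c_p/p+O(\nu^3p^{-3/2})$, where
\begin{align*}
c_p&=\big(\tfrac12s^2+js\big)a_g(p)^2+\big(\tfrac12s'^2+j's'\big)a_{g'}(p)^2\\
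&\qquad+(s+j)(s'+j')a_g(p)a_{g'}(p)+j\chi(p)+j'\chi'(p).
\end{align*}
Hence, by \eqref{pnt},
\begin{equation}\label{mgf}
\mathcal M(s,s')=\big(1+O(e^{-\nu/2})\big)\exp\Big(\sigma\big(\tfrac12s^2+js+\tfrac12s'^2+j's'\big)\Big).
\end{equation}
Now write
$$e^{-(P_g-K)^2}=\frac1{2i\sqrt\pi}\int_{(3-j)}e^{s^2/4+s(P_g-K)}\,ds .$$
Do the same for $g'$ if $W_{g'}$ is present, and otherwise put $s'=0$. The ranges where an imaginary part exceeds $\nu/2$ in absolute value contribute at most $e^{O(\nu)-\nu^2/16}$. On the remaining range we use \eqref{mgf}. The integral of the main term over $s$ is $(1+o(1))m_j$, and the integral of its absolute value is $O(\sqrt\sigma\,m_j)$. So the larger primes contribute $(1+o(1))m_0$ to each mean in \eqref{e0}, and $(1+o(1))m_1$ and $(1+o(1))m_1^2$ to those in \eqref{e1}. With \eqref{sp} and \eqref{sp2}, this proves \eqref{e0} and \eqref{e1}.

For \eqref{e2}, note that $(1+y/K)^K\ge e^{-2|y|}$ when $|y|\le K/2$. Since $K$ is even, we have the pointwise bound
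$$W_g^2\le e^{\sqrt\nu/2}e^{-2(P_g-K)^2}\ll e^{\sqrt\nu/2}\big((P_g/K)^K+e^{-K^2/2}\big).$$
By \eqref{m3} with $\ell=1$, the term $e^{-K^2/2}$ contributes $o(1)$. The Hecke relations have non-negative coefficients, so the coefficient of $\lambda(\ell)$ in $P_g^K/K!$ is bounded in absolute value by its coefficient in $\prod_{w_0<p\le w_1}\exp(|a_g(p)|\lambda(p)/\sqrt p)$. Applying \eqref{m3}, with the error terms summed as in Lemma \ref{transfer}, we obtain
$$\frac{\langle L_g^2P_g^K\rangle}{K!}\le(\log T)^{1+o(1)}\prod_{w_0<p\le w_1}\Big(1+\frac{2a_g(p)^2}p+\frac{a_g(p)^2}{2p}+O(p^{-3/2})\Big).$$
By \eqref{pnt}, the right side is $(\log T)^{7/2+o(1)}$. As $K!/K^K=(\log T)^{-3+o(1)}$, this proves \eqref{e2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Multiply the left and right sides of \eqref{goal} by $W_g$ and sum over $g\in\G$. Call the results $\Sigma_1(f)$ and $\Sigma_2(f)$, and put $\mathfrak m=2m_1|\G|$. By \eqref{size}, $m_1^2|\G|=(\log T)^{1/2+3\varepsilon/2+o(1)}$. Thus \eqref{e2} shows that the terms $g=g'$ contribute $o(\mathfrak m^2)$ to $\langle\Sigma_1^2\rangle$. Since $\langle1\rangle=1+o(1)$, it follows from \eqref{e1} that
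$$\big\langle(\Sigma_1-\mathfrak m)^2\big\rangle=o(\mathfrak m^2).$$
On the other hand, $h(-q)\le(\log T)^{3/2+\varepsilon}$, so \eqref{e0} gives
$$\langle\Sigma_2\rangle\le|\G|(\log T)^{-2-\varepsilon+o(1)}=o(\mathfrak m).$$

Let $\mathcal B$ be the set of forms with $T\le t_f\le2T$ and $\Sigma_1(f)\le\Sigma_2(f)$. Each of these has $\Sigma_1\le\mathfrak m/2$ or $\Sigma_2\ge\mathfrak m/2$. By the inequalities of Chebyshev and Markov,
$$\sum_{f\in\mathcal B}\frac1{L(1,\sym^2f)}=o(T^2).$$
Cauchy's inequality and \eqref{luo} now give $|\mathcal B|=o(T^2)$. For every other form in the range we have $\Sigma_1>\Sigma_2$, and so \eqref{goal} holds for some $g$.
\end{proof}

This completes the proof of Theorem \ref{th}.

\section{Concluding Remarks}

The concentration persists at all smaller radii. If $R'\le R\le(\log t_f)^2$, then averaging $M_f(z',R')$ over the ball of radius $2R/t_f$ about $z$ produces a point $z'$ with $M_f(z',R')\gg M_f(z,R)$. Thus, for each $b<3/2$, there is a single set of forms of density one along which $\sup_{z\in U}M_f(z,R)\to\infty$ uniformly for $0<R\le(\log t_f)^b$.

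We have no upper bound for $\beta$, and do not know that it is finite. The heuristic exponent \eqref{heur} has maximum $1-2b/3$, which suggests that Heegner points can give nothing beyond Theorem \ref{th} and that $\beta=3/2$ may be the truth. Our argument also says nothing about radii $t_f^{-\delta}$ with $\delta<1$ fixed, the range considered in \cite[Problem 1(i)]{Han}, where equidistribution of typical forms remains plausible.

\end{document}
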